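\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[colorlinks]{hyperref}
\usepackage[left=3cm,right=3cm,bottom=2cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Locked animals in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An animal is a finite union of unit cubes of the cubic grid which is homeomorphic to the three-dimensional ball. Pach asked in 1988 whether every animal can be turned into a single cube by adding and removing one cube at a time, with an animal at every step. This is known to fail if only removals are allowed, and also if the moves are confined to the bounding box. We show that it fails with no restriction on the moves. The proof has three steps.

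(a) We give conditions on a finite set of cubes under which no sequence of moves can change any of them.

(b) We show that a finite system of nested shells which press on each other in a suitable way can be joined, by knotted tubes, into one animal satisfying these conditions.

(c) We construct such a system.
\end{abstract}

\keywords{Pach's animal problem. Polycubes. Shellability. Knots}
\subjclass[2020]{52B22, 52C22, 57K10}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Local moves and the lack of room}
Every polyhedral ball in $\RR^3$ can be shrunk to a cube by an isotopy. If the ball is built from the cubes of a grid, one may try to do the same one cube at a time. The only difficulty is a lack of room, because the grid may not be refined. Around the ball, however, there is unlimited room, and it is natural to expect that one can pass it inwards, loosening the ball layer by layer. The purpose of this paper is to show that this expectation is wrong: a finite set of cubes can hold itself in place.

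\subsection{Pach's animal problem}
An \emph{animal} is a finite union of cubes of the unit grid in $\RR^3$ which is homeomorphic to the closed $3$-ball. A \emph{move} adds one cube to an animal, or removes one, so that the result is again an animal. The following problem dates from 1988 \cite{OR}.

\begin{problem}[Pach]\label{pach}
Can every animal be turned into a single cube by a sequence of moves?
\end{problem}

In the plane, removals suffice. In space they do not, because there are non-shellable balls, such as Furch's ball with a knotted hole \cite{F,Z}. Small animals from which no cube can be removed were found by Shermer \cite{S}; see also \cite{DH}. More recently, Tancer \cite{T} constructed an animal which cannot be turned into a cube by moves made \emph{inside its bounding box}. We refer to \cite{T} for the history of the problem, which remained open.

We answer Problem \ref{pach} in the negative.

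\begin{theorem}\label{main}
For every $N$ there is an animal $A\subset\RR^3$ with $N$ cubes that belong to every animal obtained from $A$ by a sequence of moves.
\end{theorem}

In particular, the moves divide the animals into infinitely many classes, even up to congruence.

Section \ref{sec:freeze} lists reasons for which a cube can never change. One of them is Furch's observation that a cube crossed by a knotted spanning arc cannot be removed. It lets us freeze a row of alternating thin walls, provided that both ends of the row rest on frozen cubes. In Section \ref{sec:jam} we describe three kinds of parts, each of which is frozen once such rows press on it at a few places, and we join any system of parts that press on each other into one animal.

The main difficulty is to close the system, since the outermost parts also need something to rest on. This is done in Section \ref{sec:build}. A long square helix can bear any number of other parts, but needs support only at its two ends. We build a device which gives this support and itself needs support only from directions that point back into the system.

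\subsection{Notation and preliminaries} We use the following conventions.
\begin{itemize}
\item A \emph{cell} is a point of $\ZZ^3$, identified with the closed unit cube centered there. A set of cells is identified with their union. Intervals that describe sets of cells consist of integers.
\item Distances are taken in the maximum norm. Two sets of cells are \emph{apart} if their distance is at least $2$.
\item We write $\one=(1,1,1)$ and order vectors coordinatewise.
\item The cells of the set under consideration are \emph{black}, and all others are \emph{white}. A move \emph{flips} one cell.
\end{itemize}

We need two classical theorems, see \cite{R}. A polyhedral $2$-sphere in $\RR^3$ bounds a ball (Alexander). The genus of knots is additive under connected sum, and vanishes only for the unknot (Schubert). We also need the standard description of a move.

\begin{lemma}\label{move}
If the animals $A,A'$ differ in the cell $u$, then $u\cap\partial A$ and $u\cap\partial A'$ are complementary discs in $\partial u$.
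\end{lemma}

\begin{proof}
Say $A=A'\cup u$. Since $A$ and $A'$ are manifolds, the links of the vertices of $u$ show that $A'\cap u$ is a surface in $\partial u$. By the Mayer--Vietoris sequence it is acyclic, hence a disc. The closure of its complement in $\partial u$ is $u\cap\partial A$.
\end{proof}

\section{Cubes that can never change}\label{sec:freeze}

Let $A$ be an animal and let $\Phi$ be a finite set of cells, of either color.

A cell $u\in\Phi$ is a \emph{corner} if there are perpendicular unit lattice vectors $e,e'$ such that $u+e$, $u+e'$ and $u+e+e'$ lie in $\Phi$, the first two have the color of $u$, and the third does not.

A \emph{gate} is a pair of black cells $p,f\in\Phi$ with a common face such that, for each of the four unit lattice vectors $e\perp p-f$, one of $p+e$, $f+e$ is a white cell of $\Phi$. The common face is then a properly embedded disc, and cuts $A$ into two \emph{pieces}.

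An \emph{arc at} $u\in\Phi$ is a polygonal path from $(u+v)/2$ through $u$ to $(u+v')/2$, where $v,v'\in\Phi$ are distinct cells at distance $1$ from $u$, of the color opposite to that of $u$. Its ends lie on $\partial A$. Joining them by a simple path on $\partial A$ gives a \emph{closure} of the arc. Since $\partial A$ is a sphere, all closures of an arc have the same knot type.

Finally, a link $\ell\cup\ell'$ is \emph{braided} if it is obtained from the $(2,3)$ torus knot, written as a closed $2$-braid, together with its axis $\ell$, by tying some knot $J$ locally in the torus knot.

\begin{theorem}[Locking criterion]\label{criterion}
Suppose that every $u\in\Phi$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $u$ is a corner.
\item[(ii)] $u$ belongs to a gate $\{p,f\}$, and each piece contains a cell of $\Phi\setminus\{p,f\}$.
\item[(iii)] Some arc at $u$ has a knotted closure.
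\item[(iv)] $u$ is black, and there are arcs at $u$ and at a black cell $u'\in\Phi$ apart from $u$, with disjoint closures $\ell$ and $\ell'$, such that $\ell\cup\ell'$ is braided.
\end{enumerate}
Then no sequence of moves starting from $A$ flips a cell of $\Phi$.
\end{theorem}

\begin{proof}
Let a move flip $u$ and turn $A$ into $A'$. It suffices to show that $u\notin\Phi$ and that the hypothesis holds for $A'$.

Suppose that $u\in\Phi$. In case (i), four cells around an edge of $A'$ have alternating colors, so $A'$ is not a manifold. In case (ii), $A'$ has cells in both pieces and no face joins them, although the cells of an animal are connected through faces. In case (iii), both ends of the arc lie in the disc $u\cap\partial A$. Close the arc in this disc. The cone from the center of $u$ spans this closure, so it is unknotted.

In case (iv), $\ell'$ has the knot type $K=T\#J$, where $T$ is a trefoil. The arc at $u'$ spans the ball $A'$, and it can be closed on $\partial A\cap\partial A'$. Hence, removing a thin collar from $A'$, we get a ball $\Omega$ which misses $\ell$ and meets $\ell'$ in a single arc of knot type $K$. Pass to the double cover of $S^3$ branched over the unknot $\ell$. The $(2,3)$ torus knot lifts to the $(2,6)$ torus link, whose components are unknotted. So both lifts of $\ell'$ have the type $J$. But $\Omega$ lifts too, and shows that $K$ is a connected summand of $J$. This contradicts the additivity of the genus.

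Thus $u\notin\Phi$, and all corners, gates and arcs persist. The pieces of a gate are the two components of the face adjacency graph after the edge $pf$ is deleted. Those of the smaller animal lie in those of the larger, so (ii) persists. The ends of the arcs lie on both $\partial A$ and $\partial A'$, so the arcs can meet $u$ only on the common boundary of the two discs of Lemma \ref{move}. Pushing one disc across $u$ onto the other therefore takes closures to closures by an isotopy. Hence (iii) and (iv) persist.
\end{proof}

\section{Locked animals from jammed systems}\label{sec:jam}

In this section we reduce Theorem \ref{main} to a packing problem. Fix an absolute constant $w$, so large that the few knotted tubes described below fit in boxes with sides at least $w$.

An \emph{onion} of even \emph{radius} $r\ge4$ is a sequence of animals $B_0\subset\dots\subset B_r$ with $B_{k-1}+[-1,1]^3\subset B_k$. Its \emph{layers} are $B_0$ and the sets $B_k\setminus B_{k-1}$. Even layers are black and odd layers are white. The spheres $S_k=\partial B_k$ are pairwise disjoint. Two onions are apart if their outermost balls are.

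\subsection{Three kinds of parts}
A \emph{part} has a \emph{wire}, which is an animal whose cells form a path, and a \emph{hull}, which is a union of boxes containing the wire. The ends of the wire lie in boxes of the hull called \emph{chambers}. Each chamber comes with a direction. Let $G_k$ be the hull with every chamber prolonged by $wk$ in its direction. The onion of the part is
\[
B_0=\text{the wire},\qquad B_k=G_k+[-k,k]^3\quad(1\le k\le r).
\]
Thus beyond each chamber the onion has a \emph{horn}: a stack of boxes with sides at least $w$, one in each layer $k\ge1$. We call these boxes \emph{rooms}.

Some cells in and next to the wire are \emph{marked}. Some of the white marked cells are \emph{demands}, and each demand shares a face with a black marked cell. We allow all images of the following parts under symmetries of the grid, including reflections.

\subsubsection*{The rod}
Let $a<0<b$ be large multiples of $4$. In the column $[a,b]\times[0,1]^2$ color black the cells with
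\[
y=1,\quad z=1,\quad y=0,\quad z=0\qquad\text{for }x\equiv0,1,2,3\pmod4\text{, respectively.}
\]
They form a helix from $(a,1,0)$ to $(b,1,1)$. The wire continues it by straight segments through $(a,1,-2)$ to $(0,1,-2)$, and through $(b,1,3)$ to $(0,1,3)$. The hull is the union of
\[
[a+1,b-1]\times[0,1]^2,\qquad [a,0]\times\{1\}\times[-2,1],\qquad[0,b]\times\{1\}\times[0,3]
\]
and the chamber $[-w,w]\times[-w,1]\times[-w,w]$, with direction $+z$. We say that the \emph{axis} of the rod is along $x$ and its \emph{legs} are along $z$. The marked cells are the whole column, the cell $(a,1,-1)$, and the demands
\[
\begin{array}{l|ccc}
&\text{socket}&\text{front}&\text{side}\\\hline
a\text{-end}&(a,0,1)&(a-1,1,-1)&(a,2,-1)\\
b\text{-end}&(b,0,0)&(b+1,1,0)&(b,2,0)
\end{array}
\]
The black domino turns by a right angle from each section to the next. So if a cell has the same color as its neighbor in an adjacent section, then the other cell of its color in its own section does not, and the first cell is a corner. This covers the whole column except for the two sockets and the cells $(a,1,0)$, $(b,1,1)$. The pairs $\{(a,1,-1),(a,1,0)\}$ and $\{(b,1,0),(b,1,1)\}$ are gates.

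\subsubsection*{The fork}
The wire consists of the two segments $\{\pm1\}\times\{0\}\times[-d,h]$, joined at the bottom by a path that ties a trefoil in the \emph{knot box} $[-1,1]\times[-w,0]\times[-d-w,-d]$. (Draw a diagram in the plane $x=-1$ and use the plane $x=1$ for overpasses.) The hull is the union of the knot box, the \emph{arm} $[-1,1]\times\{0\}\times[-d,h]$, and the chamber
\begin{equation}\label{chamber}
[-w,w]\times[0,w]\times[h,h+w],\qquad\text{with direction }+z.
\end{equation}
The marked cells are $(\pm1,0,0)$, $(\pm1,0,1)$, the \emph{middle cell} $(0,0,0)$, and the demands
\[
\text{front: }(\pm1,1,0),\qquad\text{back: }(\pm1,-1,1),\qquad\text{lateral: }(\pm2,0,0).
\]
The four black marked cells form two gates.

\subsubsection*{The hook}
The wire consists of the two \emph{arms} $\{(0,0)\}\times[0,h]$ and $\{1\}\times[0,h']\times\{0\}$. The hull adds the chamber \eqref{chamber}, and its image, with $h'$ in place of $h$, under $(x,y,z)\mapsto(1-x,z,y)$. The marked cells are $[0,1]^3$, $(0,0,2)$, $(1,2,0)$, and the demands
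\begin{gather*}
\text{sockets: }(0,1,0),\ (1,0,1),\qquad\text{back: }(0,-1,2),\ (1,2,-1),\\
\text{lateral: }(-1,0,1),\ (2,1,0).
\end{gather*}
The cells $(0,0,0)$, $(1,0,0)$, $(1,1,1)$, $(0,1,1)$ are corners, with $u+e+e'$ equal to $(1,0,1)$, $(0,1,0)$, $(0,0,1)$, $(1,1,0)$, respectively. The pairs $\{(0,0,1),(0,0,2)\}$ and $\{(1,1,0),(1,2,0)\}$ are gates.

\medskip
We always take $h,h'\ge3r+2w$. Then every $B_k$ with $k\ge1$ is indeed a ball. For the rod, it is a union of boxes with a common cell. For the other parts, it is a union of a sequence of boxes in which consecutive boxes have a common cell and all other pairs are apart.

\subsection{Chains, contacts and struts}
Consider onions that are pairwise apart. A \emph{chain} is a sequence of cells $u_0,\dots,u_n$, at consecutive distances $1$ and of alternating colors, which joins black marked cells of two parts and arises in one of the two ways below. A demand is \emph{met} if it lies on a chain.

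First, let two parts have radii $r,r'$ and put
\begin{equation}\label{n}
n=r+r'+2.
\end{equation}
Their onions are apart exactly when the prolonged hulls $G_r$, $G'_{r'}$ are at distance at least $n$. A path from one wire to the other then crosses $n$ spheres, at most one in each step. So every path of $n$ steps between black marked cells is a chain, and we speak of a \emph{contact}. In particular, \emph{a demand of one part is met if it is at distance $n-1$ from a black marked cell of the other.}

The same holds for parts that are far from each other in a diagonal direction, if we put a \emph{strut} between them. This is a row of auxiliary onions, called \emph{plugs}.

\begin{lemma}\label{strut}
Let $E,E'$ be the hulls, without chambers, of two parts of radii $r,r'$. Suppose that $E$ and $E'$ are at distance $n\ge2c$, where
\[
E\subset\{q\le c\one\},\qquad E'\subset\{q\ge(n-c)\one\},\qquad n=r+r'+2+\sum_{j=1}^m(2r_j+2)
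\]
and the $r_j\ge4$ are even. Then there are onions of radii $r_1,\dots,r_m$, apart from each other and from $E+[-r,r]^3$ and $E'+[-r',r']^3$, within distance $c+(m+2)w+(w+1)\max r_j$ of the segment from $r\one$ to $(n-r')\one$, such that every path of $n$ steps from $E$ to $E'$ passes through the layers $r_j,\dots,1,0,1,\dots,r_j$ of the $j$-th onion in consecutive steps.
\end{lemma}

\begin{proof}
Let $U$ be the upward closure of $E'-n\one$, so $U\subset\{q\ge-c\one\}$. The set $D=\ZZ^3\setminus(U+\one)$ is closed downwards, and it contains $E$ because $E$ and $E'$ are at distance $n$. Put $c_j=c+(j+1)w$ and $D_j=D\cap\{q\le c_j\one\}$. Let $t_0=0$, $r_0=r$ and $t_j=t_{j-1}+r_{j-1}+r_j+2$. The $j$-th plug is the translate by $t_j\one$ of
\[
B_k=\bigl\{q\in D_j+k\one:\ q\notin D_{j-1}-(k+1)\one,\ \ q\ge-(c+2w+k)\one-(wk,0,0)\bigr\},
\]
where $0\le k\le r_j$. Clearly $B_{k-1}+[-1,1]^3\subset B_k$. The set $B_k$ is a box from which a downward closed set has been cut at the lowest vertex and an upward closed set at the highest. These two sets are apart, and neither reaches the opposite faces of the box. So a line parallel to $\one$ through the interior of the box meets $B_k$ in a nondegenerate segment that depends continuously on the line. Hence $B_k$ is a ball.

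The $j$-th plug lies in $D_j+(t_j+r_j)\one$ and avoids $D_{j-1}+(t_{j-1}+r_{j-1}+1)\one$. Also $E+[-r,r]^3$ lies in $D_0+r\one$, and $E'+[-r',r']^3$ avoids $D+(t_m+r_m+1)\one$. Thus all these sets are apart.

The $i$-th cell $u_i$ of a path of $n$ steps satisfies $u_i-i\one\in D_0\cap U$, and $U$ is the complement of $D-\one$. So $u_i$ lies in the $k$-th ball of the $j$-th plug exactly when $|i-t_j|\le k$.
\end{proof}

If the plugs are also apart from the rest of the two onions, these paths again cross one sphere in each step. Those between black marked cells are the chains of the strut. They satisfy $u_i-i\one\in[-c,c]^3$.

The term $(wk,0,0)$ gives each plug a horn with rooms. Its core $B_0$ also contains a \emph{ring}: the cells of its box with one coordinate at least $c_{j-1}$ and another at most $-c-w$. The ring consists of six bars of thickness at least $w$, along the six edges of the box that miss the lowest and the highest vertex. The first room stands on the ring.

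\subsection{Joining the layers}
\begin{definition}
A \emph{jammed system} is a nonempty finite family of parts and struts such that the onions are pairwise apart, every demand is met, and the end of a horn of each onion is joined to infinity by a corridor of width $w$. The corridors must miss each other, the onions and the chains.
\end{definition}

\begin{theorem}\label{jammed}
For every jammed system there is an animal which contains all its black marked cells, and from which no sequence of moves removes any of them.
\end{theorem}

\begin{proof}
Choose a chain for each demand. Let $\Phi$ consist of the marked cells and the cells of these chains. We start with the union of the black layers, which is bounded by disjoint spheres, and join these spheres one pair at a time by tubes. A tube is made by flipping the cells of a path from one sphere to the other, or all cells within distance $1$ of the path for a \emph{thick} tube. \emph{In each tube we tie a trefoil}, in a box which at that moment contains nothing else.

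In the onion of a part, tube $1$ continues one end of the wire through its chamber to $S_1$. In the horn at the other end, a thick tube $2$ joins $S_1$ to $S_2$. Tube $3$ continues this other end of the wire through its chamber, along the middle of tube $2$, and through the third room to $S_3$. For $k\ge4$, tube $k$ joins $S_{k-1}$ to $S_k$ in the $k$-th room.

In a plug, a thick tube $1$ joins $S_0$ to $S_1$ in the first room. Tube $2$ starts on $S_0$ next to tube $1$ and runs twice around the ring, following a $(2,3)$ torus knot except for a short piece. It then passes along the middle of tube $1$ and through the second room to $S_2$. For $k\ge3$, tube $k$ joins $S_{k-1}$ to $S_k$ in the $k$-th room.

Finally we join the onions through the corridors. Every tube joins two different spheres, so we end with a single sphere, and it bounds an animal $A$. Chains cross layers only where these are one cell thick, so no cell of $\Phi$ has been flipped. We check the hypothesis of Theorem \ref{criterion}.

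A marked cell which is not a demand is a corner, or belongs to a gate, or is the middle cell of a fork. The pieces of a gate contain the layers $2$ and $4$ of its onion, one each, and both layers contain cells of a chain. This gives (ii). The arc at a middle cell between $(\pm1,0,0)$ closes along the wire to a trefoil, which gives (iii).

Every other $u\in\Phi$ is an inner cell of a chain, and its two neighbors on the chain define an arc. Unless $u$ lies in the core of a plug, the ends of the arc are on different spheres at the start. Consider the tube that first puts them on the same sphere. A closure runs once along this tube, so it has a trefoil summand and is knotted. It can be chosen to avoid the feet of all later tubes. This gives (iii).

Let $u$ lie in the core $B_0$ of a plug, and let $u'$ be a cell of the same chain in layer $2$. Close the arc at $u$ on $S_0$, away from the tubes, to get $\ell$. Up to an isotopy that avoids the inside of the ring, we may close it instead by the two half-lines in the directions $\pm\one$. A chain is a shortest path, so one coordinate increases at each of its steps. The resulting curve is monotone in this coordinate and stays near the diagonal, so $\ell$ is the axis of the ring. Close the arc at $u'$ along tube $2$ and back along the outside of tube $1$ to get $\ell'$. A slight enlargement of $B_0$ contains $\ell$ and meets $\ell'$ in a single arc, which closes up to the $(2,3)$ torus knot in the ring. The rest of $\ell'$ adds a local knot. So $\ell\cup\ell'$ is braided, which gives (iv).
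\end{proof}

\section{Construction of a jammed system}\label{sec:build}

Everything in this section depends on a large integer $\lambda$. We describe the \emph{limit picture}, obtained by dividing by $\lambda$ and letting $\lambda\to\infty$. Thus a part of radius $\rho$ has $r=\rho\lambda+O(1)$, and its onion tends to the $\rho$-neighborhood of a few segments parallel to the axes. Its horns have length $O(\rho)$. Onions with disjoint limits are apart for large $\lambda$, so we need exact coordinates only where the limits touch.

By Lemma \ref{strut}, with $c$ independent of $\lambda$ and with $m$ large and of suitable parity, a strut can have any large even length $n$ and can be made as thin as we like in the limit picture. We therefore treat struts as segments, and choose their thickness last.

\subsection{Three ways to meet a demand}\label{ways}
Project an end of a rod along its legs. After a translation and a reflection, the hull without the chamber projects into
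\begin{equation}\label{profile}
\{x\le-1,\ 0\le y\le1\}\cup\{(0,1)\}.
\end{equation}
There are black marked cells over $(0,1)$ and $(-1,0)$. The socket, front and side demands lie over $(0,0)$, $(1,1)$ and $(0,2)$.

\subsubsection*{Supports}
Between its chamber and its $b$-end, the hull of a rod lies in the quadrant $y,z\ge0$, and the edge of this quadrant contains two black marked cells in every four. We call this stretch \emph{plain}. A \emph{support} of a rod end is a rod of much smaller radius, with axis parallel to the legs of that end, which passes the end with its plain stretch. With $n$ as in \eqref{n}, put the edges of the quadrants of three supports over
\begin{equation}\label{supports}
(n-1,\,1-n),\qquad(n,\,n/2),\qquad(0,\,n+1),
\end{equation}
with the quadrants inside $\{x\ge n-1,\,y\le1-n\}$, $\{x\ge n\}$ and $\{y\ge n+1\}$. These sets are at distance $n$ from \eqref{profile}. The three supports meet the socket, the front and the side demand by contacts. The legs of a support may be along either axis perpendicular to it.

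\subsubsection*{Simple struts}
Let $u=p+e$ be a lateral demand, or the side demand of a rod, where $p$ is a black marked cell. The hull without chambers lies in $\{q:\langle q-p,e\rangle\le0\}$. Let $\sigma\in\{\pm1\}^3$ satisfy $\langle\sigma,e\rangle=1$, and suppose that the long arms, or the axis, leave $p$ in directions $e'$ with $\langle\sigma,e'\rangle<0$. Take a rod whose axis leaves one of its ends in a direction $e'$ with $\langle\sigma,e'\rangle>0$. Suppose that a black marked cell $p'$ of this end minimizes $\langle\cdot,e\rangle$ on its hull without the chamber, and place it at $p'=u+(n-1)\sigma$. Then Lemma \ref{strut} applies, after reflections, and $u$ is met.

\subsubsection*{Socket struts}
In the coordinates of \eqref{profile}, take a second rod with parallel legs, at a height differing by $n-5$ in either direction. Put a socket of this rod over $(n-1,2-n)$, with its black neighbors over $(n-1,1-n)$ and $(n,2-n)$. Its axis may leave this end in the direction $+x$ or $-y$. In both cases its hull without the chamber projects into $\{x\ge n\}\cup\{x\ge n-1,\,y\le1-n\}$, at distance $n$ from \eqref{profile}. So Lemma \ref{strut} gives a strut in the direction $(1,-1,\pm1)$. It meets the socket and the front demand of the first rod, and the socket of the second.

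\subsection{The clamp}
This is the central construction. All its demands in the directions $+y$ and $+z$ are met inside it.

\begin{proposition}\label{clamp}
There is a finite family of parts, called a \emph{clamp}, whose onions are pairwise apart and which has the following properties.
\begin{enumerate}
\item[(i)] Every demand is met by a contact, or can be met by a simple or socket strut along a half-line which starts in the plane $y+z=0$ and has direction $(\pm1,-1,-1)$. We call these half-lines \emph{outputs}. After leaving their own onions, they miss each other and all onions.
\item[(ii)] One rod end, the \emph{input}, has legs along $z$ and can receive a socket strut, or a simple strut with $e=(1,0,0)$, arriving in the direction $(1,1,-1)$.
\item[(iii)] Each output has a prescribed direction, $y$ or $z$, for the legs of the rod that receives it. The plane spanned by the output and this direction contains no other output parallel to it.
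\item[(iv)] No output of direction $(1,-1,-1)$ has the same value of $x+z$ as the input.
\end{enumerate}
\end{proposition}

\begin{proof}
Call rods and forks \emph{upright} if they are oriented as in their definition, up to the reflection in $x$. Call their images under $(x,y,z)\mapsto(-x,z,y)$ \emph{lying}. Hooks are oriented as in their definition and count as both. A part is \emph{at} $(s,x)$ if its origin tends to $(x,s,-s)$. A \emph{post} is a rod of radius $1/2$ and length $1$, with its chamber in the middle.

\emph{The layout.} Put hooks $H_1,H_2$ of radius $1/2$ at $(0,0)$ and $(0,6)$. Consider the polygonal \emph{lanes} with vertices
\begin{align*}
L_1&:\ (-40,6),\ (-38,6),\ (-26,0),\ (0,0),\\
L_2&:\ (-20,2),\ (-18,2),\ (-10,6),\ (0,6),\\
L_3&:\ (-6,-2),\ (-4,-2),\ (-2,-1),\ (40,-1),\\
L_4&:\ (-6,4),\ (-4,4),\ (-2,5),\ (20,5).
\end{align*}
At the first vertex of $L_i$ put an upright post $P_i$. The $b$-end of $P_2$ points towards $-x$, and those of the others towards $+x$. The half-turn $(s,x)\mapsto(-s,6-x)$ exchanges the hooks, and gives lanes $L_i'$ that start at lying posts $P_i'$. The lanes $L_1,L_2$ end at $H_1,H_2$. The lanes $L_3,L_4$ end half a unit beyond the $b$-ends of $P_1',P_2'$. See Figure \ref{lanes}.

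\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=0.155,yscale=0.45,font=\small]
\draw (-40,6)--(-38,6)--(-26,0)--(0,0);
\draw (-20,2)--(-18,2)--(-10,6)--(0,6);
\draw (-6,-2)--(-4,-2)--(-2,-1)--(40,-1);
\draw (-6,4)--(-4,4)--(-2,5)--(20,5);
\draw[dashed] (40,0)--(38,0)--(26,6)--(0,6);
\draw[dashed] (20,4)--(18,4)--(10,0)--(0,0);
\draw[dashed] (6,8)--(4,8)--(2,7)--(-40,7);
\draw[dashed] (6,2)--(4,2)--(2,1)--(-20,1);
\foreach \s/\x/\i in {-40/6/1,-20/2/2,-6/-2/3,-6/4/4}{
 \draw[line width=2pt] (\s,\x-0.5)--(\s,\x+0.5);
 \node[left] at (\s,\x) {$P_{\i}$};}
\foreach \s/\x/\i in {40/0/1,20/4/2,6/8/3,6/2/4}{
 \draw[line width=2pt] (\s,\x-0.5)--(\s,\x+0.5);
 \node[right] at (\s,\x) {$P'_{\i}$};}
\node[fill=white,inner sep=1pt] at (0,0) {$H_1$};
\node[fill=white,inner sep=1pt] at (0,6) {$H_2$};
\end{tikzpicture}
\caption{The lanes $L_i$ (solid) and $L_i'$ (dashed). The coordinate $s$ is horizontal and $x$ is vertical.}
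\label{lanes}
\end{figure}

We fill each $L_i$ with upright forks, so that the $s$-coordinates of consecutive parts, including the parts at its two ends, differ by the sum of their radii. The lanes $L_3,L_4$ have \emph{special} forks of radius $1/2$ at $(1,-1)$ and $(1,5)$. All other forks have radius at most $1/3$, and their $s$-coordinates are not integers. The lanes $L_i'$ are filled in the same way with lying forks.

An upright part of radius $\rho$ at $(s,x)$ lies within $\rho$ of the half-line going up from $(x,s,-s)$, except that a post also extends sideways at its own level. So, leaving aside the ends of the posts, two upright parts can touch only if $|s-s'|$ and $|x-x'|$ are at most the sum of the radii. An upright part at $(s,x)$ can touch a lying one at $(s',x')$ only if $s'-s$ and $|x-x'|$ are at most this sum. Under these conditions on $s$ and $s'$, parts on different lanes have $|x-x'|\ge1$. A post is at distance at least $2$ from every lane that passes it. Hence the only limits that touch are those of consecutive parts on a lane, and those of a hook and its two special forks.

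\emph{The contacts.} We describe them for upright forks; the others follow by symmetry. With $n$ as in \eqref{n}, we require the following displacements $(\Delta y,\Delta z)$ from the origin of the first part to that of the second.
\[
\begin{array}{l|l|l}
\text{contact}&(\Delta y,\Delta z)&\text{demands met}\\\hline
\text{post, fork}&(n+1,\,-n)&\text{side demands; back demands}\\
\text{fork, fork}&(n,\,-n)&\text{front demands; back demands}\\
\text{fork, hook}&(n,\,-n-1)&\text{front demands; the back demand }(0,-1,2)\\
\text{fork, lying post}&(n,\,-n)&\text{front demands}\\
\text{hook, special fork}&(n,\,-n)&\text{the socket }(0,1,0)
\end{array}
\]
In the last row we also require $\Delta x=-n$.

In the first four rows the differences in $x$ between the cells concerned are smaller than $n$ by a positive multiple of $\lambda$, so only $(y,z)$ matters. In the first row the side demands $(2,0)$, $(2,-1)$ are at distance $n-1$ from the black cell $(n+1,1-n)$, and the back demands $(n,1-n)$ are at distance $n-1$ from $(1,0)$. In the next three rows the second part has a black marked cell at $(n,1-n)$, at distance $n-1$ from the front demands $(1,0)$. For a lying post this cell is at its $b$-end. The back demands $(n-1,1-n)$ are at distance $n-1$ from $(0,0)$. In the last row the socket is at distance $n-1$ from the black marked cell $(1-n,n,1-n)$.

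We must also check that the prolonged hulls are at distance at least $n$. Give the successive forks of a lane the depths $d=w,2w,3w,\dots$. Then the knot box of the second part lies at least $n$ below the first part. Let the lengths $h$ decrease so fast with $s$ that the upper chamber of a fork or hook lies far above all onions with larger $s$. In the first three rows, what remains of the two hulls differs by at least $n$ in $y$. In the fourth row the same is true of the plain stretch of the post. The rest of the post is, in the limit, at distance at least $1$ from the fork in $x$. In the last row the arm of the fork is at distance $n$ from one arm of the hook in $y$, and from the other in $x$. Its chamber has $y\ge n$ and is far above the latter arm.

\emph{Consistency.} Attach to the origin of an upright part the pair $(y+z,\ y\bmod2)$. The displacements above agree with the following values.
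\[
\begin{array}{c|c|c|l}
\text{lane}&\text{post}&\text{forks}&\text{last part}\\\hline
L_1&(0,0)&(1,1)&H_1:\ (0,1)\\
L_2&(0,1)&(1,0)&H_2:\ (0,0)\\
L_3&(-1,0)&(0,1)&P_1':\ (0,1)\\
L_4&(-1,1)&(0,0)&P_2':\ (0,0)
\end{array}
\]
For $L_i'$ use the same first entries and the opposite second entries, read as $z\bmod2$. The parts $H_1,H_2,P_1,P_2,P_1',P_2'$ occur in both lists. They have $y+z=0$, and the two prescriptions coincide. Each special fork has the same pair as its hook, as required.

Now place the posts, hooks and special forks with these values, keeping their coordinates and radii fixed modulo $4$ as $\lambda$ varies. Each remaining stretch of a lane imposes one equation: the sum of $2r+2$ over its forks is a given even integer. It is solvable in even $r$ once the number of forks has the right parity.

\emph{The outputs.} The demands not yet met are the lateral ones, and the socket and front demands of the posts. Their struts go in the direction $(1,-1,-1)$ on the $+x$ side of a part and $(-1,-1,-1)$ on the other. All long arms point towards $+y$ or $+z$, so Section \ref{ways} applies.

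A part of radius $\rho'$ at $(s',x')$ lies in $\{y\ge s'-\rho',\ z\ge-s'-\rho'\}$. So it can contain the point $(x\pm t,\,s-t,\,-s-t)$ of an output of another part only if $t+|s-s'|\le\rho'$. This excludes consecutive parts, and all others are too far away in $x$. The input is the $a$-end of $P_1$. A strut reaches it through the empty region $y<-40-\frac12$, which gives (ii).

Finally we perturb the limit picture slightly, moving each hook together with its special forks. We can arrange that different parts have different values of $s$, that different starting points of outputs have different values of $x-s$, and that no end of a post shares its value of $x+s$ with another starting point. An output lies in the plane $y-z=2s$, and the two outputs of one part diverge. This completes (i). For socket struts the legs are those of the post. For simple struts take the legs along $y$ if the direction is $(1,-1,-1)$, and along $z$ otherwise. The plane in (iii) is determined by $x-s$ for a simple strut, and by $x-s$ or $x+s$ for a socket strut. This gives (iii). Since $x+z=x-s$, and the output at the input has direction $(-1,-1,-1)$, we also get (iv).
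\end{proof}

\subsection{Stations}
Let a rod end at the origin, pointing towards $+y$, with legs along $z$. Put a clamp with its input at $t(1,1,-1)$, and its mirror image in $x$ with its input at $2t(-1,1,-1)$, where $t$ is much larger than the diameter of a clamp. Join the rod to one of them by a simple strut for its side demand, and to the other by a socket strut. We call this a \emph{station}. It meets all three demands of the rod end, and it can be built at any scale that is large compared with the radius of the rod.

The outputs of a station have directions $(\pm1,-1,-1)$. They enter the half-space $y+z<0$, and those of different clamps have different values of $y-z$. So they miss each other and the rest of the station. Moreover:
\begin{enumerate}
\item[(S1)] The plane spanned by an output and its leg direction contains no other output of the station parallel to it.
\item[(S2)] No output is coplanar with the axis of the rod.
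\end{enumerate}
Indeed, (S1) follows from (iii), since each of $x\pm y$, $x\pm z$ differs by at least $2t$ between the two inputs. For an output of direction $(\pm1,-1,-1)$, (S2) says that $x\pm z\neq0$ on it. This follows from (iv) for one clamp, and from the size of $t$ for the other.

\subsection{Screens}
It remains to receive the outputs without creating new stations. For each ordering $(i,j,k)$ of the coordinates consider the rectangles
\[
\{|p_i|\le12,\ |p_j|\le7,\ p_k=0\},\qquad\{|p_i|\le6,\ |p_j|\le4,\ p_k=\pm8\}.
\]
We call them \emph{screens of direction} $e_j$. The two sides parallel to $e_i$ are their \emph{rails}. Rods called \emph{frames} will run along the rails, with a small station at each end. Up to symmetry there are two cases. At $(12,7,0)$ we take $e_1,e_2$ as the $y$- and $z$-axes of the station, and at $(6,4,8)$ we take $e_1,e_3$. The table shows that every output \emph{hits} the interior of a screen whose direction is its leg direction.
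\[
\begin{array}{c|c|c|c|c}
\text{station}&\text{output}&\text{legs}&\text{hit}&\text{plane}\\\hline
(12,7,0)&(-1,-1,\pm1)&e_1&(5,0,\pm7)&p_2=0\\
(12,7,0)&(-1,-1,\pm1)&e_2&(8,3,\pm4)&p_1=8\\
(6,4,8)&(-1,1,-1)&e_1&(2,8,4)&p_2=8\\
(6,4,8)&(-1,1,-1)&e_3&(0,10,2)&p_1=0\\
(6,4,8)&(-1,-1,-1)&e_1\text{ or }e_3&(2,0,4)&p_2=0
\end{array}
\]
This remains true under small perturbations. The \emph{crossbar} of an output is the segment through its hit that joins the two rails at right angles.

We shall use radii $\rho_1\gg\rho_2\gg\rho_3$. At each hit we put an end of a \emph{receiver}. This is a rod of radius $\rho_1$ and length $10\rho_1$, with its chamber in the middle, its legs along the crossbar, and its axis parallel to the rails and leading away from the strut. A socket strut arrives at its socket. A simple strut is made to arrive at the other corner of the end, from the direction $(1,1)$ in \eqref{profile}. This determines on which side of the screen the side demands of the receiver lie. By choosing the even length of the strut, we can prescribe the coordinate of the receiver normal to the screen, up to parity. We therefore replace every screen by four nearby parallel copies, one for each side and parity, and send each output to the appropriate copy. \emph{All receivers on one screen then have exactly the same position in the normal direction.}

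The remaining demands at both ends of a receiver are met by supports of radius $\rho_2$, placed symmetrically at the two ends. We omit the support of a socket that is met by a strut. These supports run along the crossbar from rail to rail. Their legs are parallel to the rails, and their chambers are near one rail. By \eqref{supports} they miss the strut, and they lie at three levels in the normal direction that depend only on the screen.

Let all supports at one level of one screen end at the same two coordinates. In the projection along the rails their ends coincide. Hence three supports of radius $\rho_3$ along each rail meet the demands of \emph{all} of them. These are the frames. Their legs are chosen as their stations require, and their chambers lie beyond the last crossbar. There are nine frames along each rail, however many outputs hit the screen. The description is therefore finite, and every demand is met.

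\begin{lemma}\label{generic}
The parameters can be chosen so that this is a jammed system for all large $\lambda$.
\end{lemma}

\begin{proof}
First regard the stations as points. Shift the planes and the rails slightly, so that the lines of the rails are disjoint and no rail lies in the plane of another screen. Each station can slide along its rail, as we vary the length of its frame. No output or crossbar lies on the line of a rail. So for generic positions the stations are distinct, and none lies on an output or a crossbar of another. We may also assume that the distances from a station to the planes of the screens that it hits are distinct. Here and below we impose the conditions for all the finitely many ways of assigning copies of screens to outputs.

Now give the stations small positive scales. Each station then misses all other stations, their outputs, all crossbars and all other rails. We claim that for generic positions and scales, the outputs, crossbars and rails meet only where they are meant to.

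Suppose that two of these segments do not belong to the same station. By (S2), sliding and rescaling a station moves each of its outputs in two independent transversal directions. So generically an output misses any segment that does not belong to its station. It also follows that a crossbar moves transversally in its screen. So generically it misses the parallel crossbars of other stations, the crossbars of other stations in other screens, and the rails of other screens.

Suppose that both segments belong to the same station. Its outputs miss each other. Its crossbars are perpendicular to its $x$-axis, and the two directions of outputs lead to opposite sides in $x$. So it is enough to consider parallel outputs. By (S1), the crossbar of one misses the other. Their crossbars are distinct and parallel if they are in the same screen, again by (S1). Otherwise they have different $x$-coordinates. This proves the claim.

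Next choose $\rho_1$, then $\rho_2$, then $\rho_3$, each small enough. The supports of one receiver are then disjoint, and so are the nine frames of a rail. Seen along a rail, the two struts of a station leave their frame diagonally. They miss the other frames: no two of the points $(1,-1)$, $(1,\frac12)$, $(0,1)$ given by \eqref{supports} lie on a common diagonal, and frames of different levels are displaced almost normally to the screen. Last, make the struts thin enough. The only limits that now touch are those of the contacts and struts checked above.

The exact coordinates are chosen in the following order: the normal coordinates of the receivers and the ends of their supports on each screen, the frames, the clamps, the receivers, and their supports. The conditions for the contacts between supports and frames involve only the first two choices. Every other condition only places a new clamp or rod relative to one placed earlier. So they can all be satisfied, and the onions are pairwise apart.

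It remains to find the corridors. The check of the layout in Proposition \ref{clamp} used entire half-lines, so every horn in a clamp can be continued straight out of the clamp. The rest of the limit picture is a thin neighborhood of finitely many segments, which does not separate space, and its horns end on its outside. Thus the end of each horn borders on the unbounded component of the complement of the limit picture. Disjoint polygonal paths in this open set give corridors of width $w$ for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{jammed} to the system of Lemma \ref{generic}. The helix of a frame consists of black marked cells, and has more than $N$ cells when $\lambda$ is large.
\end{proof}

\section{Discussion and open problems}

\subsection{The size of a locked animal}
Our example uses several widely separated scales and is enormous, while animals that merely admit no removal can be small \cite{S}.

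\begin{question}
What is the least number of cubes in an animal that cannot be turned into a single cube?
\end{question}

\subsection{The role of knots}
Condition (i) of Theorem \ref{criterion} uses only that animals are manifolds, and an infinite helix is frozen by this condition alone. To make the example finite we used the other three, which are global.

\begin{question}
Is there a nonempty finite set of cells in $\ZZ^3$, colored according to some animal, in which every cell is a corner?
\end{question}

\subsection{Recognition}
The animals that can be turned into a cube can be listed by an algorithm. By Theorem \ref{main} this list is not the list of all animals.

\begin{question}
Is it decidable whether a given animal can be turned into a single cube?
\end{question}

\end{document}
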